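\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cor}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\begin{document}

\title{Mean field limit and resonant relaxation for Newtonian point masses around a heavy centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
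A system of $N$ point masses with independent initial data is considered. They orbit a much heavier body and attract each other by Newton's law, without softening or noise. The orbit-averaged Vlasov equation of S. Sridhar and J. Touma is derived on every bounded interval of its own time scale, with propagation of chaos in total variation and Gaussian fluctuations. The mass ratio is required to be at least $N^{2+\kappa}$ if the centre is fixed, and a larger power of $N$ if it is free. In the second range, the Rauch--Tremaine time scale of resonant relaxation is also established, by matching upper and lower bounds.
\end{abstract}

\section{Introduction}

We consider $N$ stars of mass $\varepsilon$ in $\mathbb{R}^{3}$, moving around a heavy body:
\begin{equation}
\ddot x_{i}=K(x_{i})+\varepsilon\sum_{j\neq i}\mathcal{K}(x_{i},x_{j}),\qquad
K(x)=-\frac{x}{|x|^{3}},\qquad\mathcal{K}(x,x')=K(x-x')+\eta K(x').\label{Newton}
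\end{equation}
For $\eta=0$ the centre has mass one and is held fixed. For $\eta=1$ this is the full $(N+1)$-body problem, in coordinates relative to a free centre of mass $1-\varepsilon$.

When the total mass $M=N\varepsilon$ of the stars is small, each of them follows a Kepler ellipse which deforms on the slow time scale $s=Mt$. Following Gauss, one spreads every star along its ellipse. For large $N$ the density $f_{s}$ of these rings is expected to solve the \textit{ring equation}
\begin{equation}
\partial_{s}f+\{f,\av{\Phi[f]}\}=0,\qquad\Phi[f](x)=-\int\frac{f(x',v')}{|x-x'|}dx'dv',\label{ring}
\end{equation}
where $\av{\cdot}$ is the time average over a Kepler orbit. Sridhar and Touma \cite{ST} obtained (\ref{ring}) by a formal expansion, as the collisionless theory of star clusters around a massive black hole. The problem is to deduce it from (\ref{Newton}). On mean field limits of Newton's equations with independent data, the following is known:

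\begin{enumerate}
\item for smooth forces, convergence on every bounded time interval and a central limit theorem (\cite{BH}, \cite{Dob});

\item for the inverse square force in $\mathbb{R}^{3}$, convergence if the force is cut off at distance $N^{-1/3+}$ (\cite{LP}) or $N^{-5/12+}$ (\cite{FP});

\item without cutoff, convergence for milder singularities (\cite{HJ}, \cite{BDJ}, \cite{DJ1}, \cite{DJ2}), which include the planar Coulomb force and, in $\mathbb{R}^{3}$, forces of size $|x|^{-\gamma}$ with $\gamma<9-\sqrt{51}$;

\item for the exact inverse square force in $\mathbb{R}^{3}$, convergence on an explicit short time interval, recently proved by He and Lin (\cite{HL1} for repulsion, \cite{HL2} for attraction).
\end{enumerate}

None of these results covers (\ref{ring}), where one has to follow the exact force for a number of revolutions of order $1/M$. The classical averaging theorems \cite{LM} do not apply either. They concern a fixed number of degrees of freedom and a smooth perturbation, while here the ellipses cross and the perturbation is singular, see \cite{GM}. We are not aware of a previous derivation of (\ref{ring}) from the unsoftened system.

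In this paper we give one. Call a probability density $f_{0}(x,v)$ \textit{admissible} if it is constant along Kepler orbits and $f_{0}^{1/6}\in C_{c}^{2}(\Y)$, where $\Y$ is the manifold of bounded orbits described in Section \ref{sect notations}. Any positive smooth function on $\Y$, multiplied by a standard bump function of the semi-major axis and normalized, is an example. For admissible data (\ref{ring}) has a unique global classical solution (Proposition \ref{prop ring}). We let $N\rightarrow\infty$ under one of the two conditions
\[
\text{(a)}\quad\eta=0,\quad\varepsilon\leq N^{-2-\kappa}\text{ for some fixed }\kappa>0;\qquad\qquad
\text{(b)}\quad\eta\in\{0,1\},\quad\varepsilon\leq N^{-A},
\]
where $A$ is the absolute constant of Proposition \ref{prop crude}.

\begin{theorem}
\label{Thm intro}Let $f_{0}$ be admissible and let the initial data $z_{i}=(x_{i},\dot x_{i})$ of (\ref{Newton}) be independent with density $f_{0}$. Denote by $z_{i}(s)$ the solution at time $t=s/M$. Assume (a) or (b). Then, for every $T>0$:

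i) with probability tending to one, the solution exists without collisions for $s\in[0,T]$;

ii) if $n=o(N)$, the total variation distance between the law of $(z_{1}(s),...,z_{n}(s))$ and $f_{s}^{\otimes n}$ tends to zero, uniformly in $s\in[0,T]$;

iii) for every $\phi\in C^{2}(\Y)$, the random variable $N^{-1/2}\sum_{i}\left(\phi(z_{i}(T))-\int\phi f_{T}\right)$ converges in law to a centered Gaussian, whose variance is determined by the linearized equation (\ref{dual}) below.
\end{theorem}

\begin{remark}
No symmetry or stability of $f_{0}$ is assumed, and all eccentricities and inclinations are allowed. The restriction on $\varepsilon$, on the other hand, is stronger than the condition $M\rightarrow0$ of the formal theory. The long time Vlasov--Poisson limit without a central mass is not settled here. See Section \ref{sect open}.
\end{remark}

Theorem \ref{Thm intro} follows from Theorem \ref{Thm dom} below: outside an event of small probability, the law of the whole system is bounded by a constant multiple of $f_{s}^{\otimes N}$. Our second result, Theorem \ref{Thm RR}, concerns longer times. In a spherical cluster, (\ref{ring}) predicts that each star keeps its angular momentum. Rauch and Tremaine \cite{RT} argued that the fluctuations of the rings exert coherent torques, which change angular momenta by order one in a time $t\sim(\varepsilon\sqrt{N})^{-1}$ and leave the energies unchanged; see also \cite{KT}. We prove this for isotropic clusters under condition (b).

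Several tools come from earlier work. The comparison with a product law through an exponential bound on a doubly centered pair sum is the method of Jabin and Wang \cite{JW}; its pathwise form is close to Cruzeiro's quasi-invariance argument \cite{Cruz}. Square integrable kernels were treated in \cite{BDJ}. Duerinckx and Jabin \cite{DJ1}, \cite{DJ2} showed that what matters is square integrability after integration in time, studied the likelihood ratio, and noted that the inverse square force is exactly borderline for this property. Averaging in measure through Liouville's theorem goes back to Anosov and Kasuga, see \cite{LM}. The main new estimate is Lemma \ref{lemma enc}. It shows that, after averaging over many revolutions, the borderline divergence comes with a small coefficient, because two stars which pass very close to each other seldom do so repeatedly.

\subsection{Notations\label{sect notations}}

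For $z=(x,v)$ with $x\neq0$, the energy, angular momentum and eccentricity vector are
\[
h=\frac{|v|^{2}}{2}-\frac{1}{|x|},\qquad J=x\wedge v,\qquad e=v\wedge J-\frac{x}{|x|}.
\]
If $h<0$, the semi-major axis is $a=-1/(2h)$ and the period is $P=2\pi a^{3/2}$. We write $\Gamma_{t}z=(x_{t},v_{t})$ for the Kepler flow, radial orbits being continued by reflection at the origin. It acts on several particles componentwise. The average of $g$ over one period is $\av{g}$, and $\avv{k}$ is the average of $k(z,z')$ in each variable separately. The bracket is $\{f,g\}=\nabla_{x}f\cdot\nabla_{v}g-\nabla_{v}f\cdot\nabla_{x}g$.

We use the following classical facts, see \cite{CB}. The vectors $\xi^{\pm}=(J\pm\sqrt{a}\,e)/2$ have length $\sqrt{a}/2$ and satisfy the Poisson relations of two independent angular momenta. The map $z\mapsto(\xi^{+},\xi^{-})$ is a submersion of $\{x\neq0,h<0\}$ onto the five-dimensional manifold $\Y=\{|\xi^{+}|=|\xi^{-}|>0\}$, and its fibres are the Kepler orbits. Radial orbits form a submanifold of codimension two. Functions on $\Y$ are identified with $\Gamma$-invariant functions of $z$.

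Fix $0<a_{-}<a_{+}$ such that $f_{0}$ is supported in $\{a_{-}<a<a_{+}\}$. Let $\Omega=\{a_{-}\leq a\leq a_{+}\}$, with Lebesgue measure $\nu$ and velocity sections $\Omega_{x}$. Norms on $\Y$ refer to the corresponding compact set, and space integrals are over $|x|\leq2a_{+}$. Set
\[
p=p(x)=|x|^{-1/2},\qquad p'=p(x').
\]
On $\Omega$ we have $1+|v|\lesssim p$. Since $dv=|v|\,dh\,d\omega$ with $\omega=v/|v|$, and $|v|\asymp p$ for small $x$,
\begin{equation}
\int_{\Omega_{x}}|v|^{-m}dv\lesssim p^{1-m}\quad(0\leq m<3),\qquad\int p^{m}dx<\infty\quad(m<6),\qquad
\sup_{x}\int\frac{p'\,dx'}{|x-x'|^{2}}<\infty.\label{basic}
\end{equation}
Implicit constants may depend on $f_{0}$, $T$, $\kappa$ and the test functions. They do not depend on $N$, $\varepsilon$ or the parameters $r,b,\tau,\lambda,\theta$ introduced below.

\section{Kepler orbits and the nonlinear term in the ring equation}

\subsection{Kepler motion, preliminaries}

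Let $u$ be the eccentric anomaly, counted from the initial point $(x,v)$. The position $X$ and its length $R$ are
\begin{equation}
\begin{aligned}
X(u)&=-ae+(x+ae)\cos u+\sqrt{a}\,|x|v\sin u,\\
R(u)&=a-(a-|x|)\cos u+\sqrt{a}\,(x\cdot v)\sin u,\qquad dt=\sqrt{a}\,R\,du.
\end{aligned}\label{Kepler}
\end{equation}
In particular $p(x_{t})^{2}dt=\sqrt{a}\,du$, so that on $\Omega$
\begin{equation}
\int_{-\tau}^{\tau}p(x_{t})^{2}dt\lesssim\tau\qquad\text{for }\tau\geq1.\label{p average}
\end{equation}

\begin{lemma}
\label{lemma var}Let $z\in\Omega$, $\tau\geq1$, $0\leq t\leq\tau$ and $x_{t}\neq0$. Let $\phi$ be a function on $\Y$ whose first two derivatives at the orbit of $z$ are bounded by $\Theta$. Then
\[
|\nabla_{v}x_{t}|\lesssim\tau p(x)p(x_{t}),\qquad|\nabla_{v}\phi|\lesssim\Theta p(x),\qquad
|\nabla_{v}[(\nabla_{v}\phi)\circ\Gamma_{t}]|\lesssim\Theta\tau p(x)p(x_{t})^{4}.
\]
\end{lemma}

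\begin{proof}
The coefficients in (\ref{Kepler}) are bounded and their $v$-derivatives are $O(p(x))$. Differentiating $t=\sqrt{a}\int_{0}^{u}R$ at fixed $t$ gives $|\nabla_{v}u|\lesssim\tau p(x)/R$. Since $\partial_{u}X=\sqrt{a}Rv_{t}$, the first bound follows. Differentiating $v_{t}=\partial_{u}X/(\sqrt{a}R)$ gives $|\nabla_{v}v_{t}|\lesssim\tau p(x)R^{-2}$. Now regard $\phi$ as a function of $(h,J,e)$. The $v$-derivatives of $h$, $J$, $e$ are, respectively, $v$, linear in $x$, and bilinear in $(x,v)$. The other two bounds follow from the chain rule.
\end{proof}

\subsection{The ring equation}

For fixed $\vartheta$, the map $z\mapsto\Gamma_{\vartheta P}z$ is generated by a function of $h$, hence it is symplectic. Integrating over $\vartheta\in[0,1]$ we get, for $\phi$ on $\Y$ and $\rho=\int f\,dv$,
\begin{equation}
\{\phi,\av{\Phi[f]}\}=\av{\{\phi,\Phi[f]\}}=\av{(K\ast\rho)\cdot\nabla_{v}\phi}.\label{bracket}
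\end{equation}
The term $\eta K(x')$ does not contribute to the mean field: $K$ is $\nu$-integrable, and $\av{K}=0$ because $K(x_{t})=\dot v_{t}$. Equation (\ref{ring}) is the transport equation on $\Y$ of the field $\dot\xi^{\pm}=\nabla_{\xi^{\pm}}\av{\Phi[f]}\wedge\xi^{\pm}$, which preserves $a$ and $\nu$.

\begin{lemma}
\label{lemma potential}If $g$ is a function on $\Y$ supported in $\Omega$, then $\Vert\av{\Phi[g]}\Vert_{C^{j}}\lesssim n_{j}$ for $j=1,2,3$, where
\[
n_{1}=\Vert g\Vert_{\infty},\qquad n_{2}=\Vert g\Vert_{\infty}\log\left(2+\frac{\Vert g\Vert_{C^{1}}}{\Vert g\Vert_{\infty}}\right),\qquad n_{3}=\Vert g\Vert_{C^{1,1/2}}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}. Let $\rho=\int g\,dv=\iint g\,|v|\,dh\,d\omega$. For small $x$, the quantities $|x|^{1/2}|v|$, $J$ and $e$ are smooth functions of $(|x|^{1/2},x/|x|,h,\omega)$. Hence, on the ball $B(x,|x|/2)$ rescaled to unit size, the $L^{\infty}$, $C^{1}$ and $C^{1,1/2}$ norms of $\rho$ are at most $Cp(x)$ times those of $g$. Away from the origin the same is clear from $\rho=\int g\,dv$. Split $\rho$ by a smooth cutoff adapted to this ball. Apply the logarithmic and Schauder estimates for the Newtonian potential to the inner part, and $|\rho|\lesssim n_{1}p$ to the outer part. We find that $\Phi=\Phi[g]$ is of class $C^{1}$ and
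\[
|\Phi|+|\nabla\Phi|\lesssim n_{1},\qquad|\nabla^{2}\Phi|\lesssim n_{2}|x|^{-1/2},\qquad|\nabla^{3}\Phi|\lesssim n_{3}|x|^{-3/2}.
\]

\textbf{Step 2}. Near any orbit, choose an initial point depending smoothly on $y\in\Y$. By (\ref{Kepler}), $X$ and $R=|X|$ are both smooth in $(y,u)$, and
\[
\av{\Phi}=\frac{1}{2\pi a}\int_{0}^{2\pi}\Phi(X)R\,du.
\]
Let $\partial$ be a coordinate derivative in $y$. Since $R$ is smooth and nonnegative, $|\partial R|^{2}\lesssim R$. Differentiating $|X|^{2}=R^{2}$ twice,
\[
|\partial X|^{2}=(\partial R)^{2}+R\,\partial^{2}R-X\cdot\partial^{2}X\lesssim R.
\]
By Step 1, the derivatives of $\Phi(X)$ of order $j\leq3$ are therefore $O(n_{j})$ where $R>0$. In the derivatives of $\Phi(X)R$ up to order three, those of order two and three of $\Phi(X)$ are multiplied by $R$ or $\partial R$. Hence the derivatives of $\av{\Phi}$ satisfy the stated bounds and extend continuously to the radial orbits. These have codimension two, so the lemma follows.
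\end{proof}

\begin{proposition}
\label{prop ring}If $f_{0}$ is admissible, (\ref{ring}) has a unique solution $f\in C([0,\infty);C^{2})$ supported in $\Omega$. It is $f_{s}=f_{0}\circ\Psi_{s}^{-1}$, where $\Psi_{s}$ is the flow of a field of class $C([0,\infty);C^{2})$.
\end{proposition}

\begin{proof}
We argue as for the 2D Euler equations \cite{MB}. Let $f^{0}=f_{0}$ and let $f^{n+1}$ be the transport of $f_{0}$ by the field of $f^{n}$. Sup norms are conserved. With $L_{n}=\log(2+\Vert f^{n}\Vert_{C^{1}})$, Lemma \ref{lemma potential} gives $L_{n+1}(s)\leq C+C\int_{0}^{s}L_{n}$. So the $C^{1}$ norms are bounded on $[0,T]$, uniformly in $n$. The same lemma then gives
\[
\Vert f_{s}^{n+1}\Vert_{C^{2}}\lesssim1+\int_{0}^{s}\Vert f^{n}\Vert_{C^{2}},\qquad
\Vert f_{s}^{n+1}-f_{s}^{n}\Vert_{\infty}\lesssim\int_{0}^{s}\Vert f^{n}-f^{n-1}\Vert_{\infty}.
\]
By interpolation $f^{n}$ converges in $C([0,T];C^{1,1/2})$. Thus the fields, their flows, and finally $f^{n}$ converge in $C([0,T];C^{2})$. The last estimate, applied to two solutions, gives uniqueness.
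\end{proof}

\begin{definition}
An observable is a function $\phi_{s}$ on $\Y$, defined at least where $f_{s}>0$, such that $\nabla\phi$, $\nabla^{2}\phi$, $\partial_{s}\phi$ and $\partial_{s}\nabla\phi$ are continuous and bounded by $Cf_{s}^{-1/3}$.
\end{definition}

Smooth functions are observables. So is $\log f_{s}=6\log(f_{0}^{1/6}\circ\Psi_{s}^{-1})$, on every bounded time interval.

\subsection{Close encounters of two independent orbits}

For $0<r\leq8a_{+}$ set $I_{r}(z,z')=r^{-2}\one_{|x-x'|\leq r}$. This is the size of the force at distance $r$. Its squared $L^{2}$ norm is of order $1/r$, but its time averages are much smaller.

\begin{lemma}
\label{lemma enc}For $\tau\geq1$, with norms in $L^{2}(\nu\otimes\nu)$,
\begin{align}
\left\Vert\frac{1}{\tau}\int_{0}^{\tau}(pI_{r})\circ\Gamma_{t}\,dt\right\Vert^{2}&\lesssim\frac{1}{\tau}+r^{1/14},\label{enc1}\\
\left\Vert\frac{1}{\tau}\int_{0}^{\tau}(p^{2}I_{r})\circ\Gamma_{t}\,dt\right\Vert^{2}&\lesssim\log(2+1/r).\label{enc2}
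\end{align}
Moreover $\Vert\avv{pI_{r}}\Vert^{2}\lesssim r^{1/14}$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. Let $\zeta(u)=c_{0}+c_{1}\cos(u-u_{0})$ and $|\zeta(0)|\leq\delta$. If $|\zeta(u)|\leq\delta$, then
\[
|c_{1}|\,|\sin(u/2)|\,|\sin(u/2-u_{0})|=\tfrac{1}{2}|\zeta(u)-\zeta(0)|\leq\delta.
\]
One of the two sines is at least $|\sin u_{0}|/2$ in modulus, so the other is at most $2\delta/|\zeta'(0)|$. Hence $\{|\zeta|\leq\delta\}$ is contained in two arcs of length $O(\delta/|\zeta'(0)|)$.

\textbf{Step 2}. Let $|x-x'|\leq r$ and $n'=J'/|J'|$. The points $X'$ of the orbit of $z'$ satisfy $n'\cdot X'=0$ and $|X'|+e'\cdot X'=|J'|^{2}$. Along the orbit of $z$ consider
\[
\zeta_{1}=n'\cdot X(u),\qquad\zeta_{2}=R(u)+e'\cdot X(u)-|J'|^{2}.
\]
By (\ref{Kepler}) both have the form of Step 1. Both are at most $2r$ in modulus whenever $X(u)$ is within $r$ of the orbit of $z'$, in particular at $u=0$. Since $e'+x'/|x'|=v'\wedge J'$,
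\[
\zeta_{1}'(0)=\sqrt{a}\,|x|\,v\cdot n',\qquad\zeta_{2}'(0)=\sqrt{a}\,|x|\,v\cdot(v'\wedge J')+O(rp).
\]
The vectors $v'$, $n'$, $v'\wedge J'$ are mutually orthogonal and $|v'\wedge J'|=|v'||J'|\leq2$. Therefore
\[
p\left(|\zeta_{1}'(0)|+|\zeta_{2}'(0)|+r\right)\gtrsim|x|\,|J'|\,|v\wedge v'|.
\]
By Step 1, and the trivial bound $2\pi$ on the length of an arc, $X(u)$ can be within $r$ of the orbit of $z'$ only on two arcs of length $O(rD)$, where
\[
D(z,z')=\frac{p^{3}}{|J'|\,|v\wedge v'|}.
\]
Each passage through one of these arcs lasts a time $O(rD)$ and contributes $O(rD)$ to $\int p(x_{t})^{2}dt$.

\textbf{Step 3}. Let $\mathfrak{m}=r^{-3}\one_{|x-x'|\leq r}\,\nu\otimes\nu$. For $1\leq q<3/2$, the power $-q$ of the sine of an angle is integrable on the sphere. So, by (\ref{basic}),
\[
\int_{\Omega_{x}}\int_{\Omega_{x'}}D^{q}dv'dv\lesssim p^{3q}|x'|^{-q}\int_{\Omega_{x}}|v|^{-q}dv\int_{\Omega_{x'}}|v'|^{-2q}dv'\lesssim p^{2q+1}p'.
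\]
Also $r^{-3}\int_{|x'-x|\leq r}p'dx'\lesssim(|x|+r)^{-1/2}$. We deduce
\begin{equation}
\int(pD)^{5/4}d\mathfrak{m}+\int pD\,d\mathfrak{m}\lesssim1,\qquad\int p^{2}D\,d\mathfrak{m}\lesssim\log(2+1/r).\label{moments}
\end{equation}
For $j=1,2$ let $B_{j}=\int_{0}^{\tau}(p^{j}I_{r})\circ\Gamma_{t}\,dt$. Expanding the square and using the invariance of $\nu$,
\begin{equation}
\Vert B_{j}\Vert^{2}\leq2\tau\iint p^{j}I_{r}B_{j}\,d\nu d\nu=2\tau r\int p^{j}B_{j}\,d\mathfrak{m}.\label{square}
\end{equation}
By Step 2, $B_{j}\lesssim\tau D/r$ on the support of $\mathfrak{m}$. This proves (\ref{enc2}).

\textbf{Step 4}. Call a pair exceptional if $D(z,z')+D(z',z)>r^{-1/2}$, or if $|lP-l'P'|\leq Cr^{1/2}$ for some integers $1\leq l\leq C\tau$, $|l'|\leq C\tau$. Here $C$ is a large constant. For given $z'$, the second condition confines $h$ to a set of measure $O(\tau^{2}r^{1/2})$, hence $v$ to a set of volume $O(p\tau^{2}r^{1/2})$. Using (\ref{moments}) for the first condition, the exceptional pairs have $\mathfrak{m}$-measure $O(\tau^{2}r^{1/2})$.

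Take a pair which is not exceptional. Apply Step 2 to $(z,z')$ and to $(z',z)$. The times when $|x_{t}-x_{t}'|\leq r$ lie in the four sets
\[
(\Delta_{i}+P\mathbb{Z})\cap(\Delta_{j}'+P'\mathbb{Z}),\qquad i,j\in\{1,2\},
\]
where $\Delta_{i}$, $\Delta_{j}'$ are passages, of duration $O(r^{1/2})$. If one of these sets met two different translates of $\Delta_{i}$ within $[0,\tau]$, the difference of the two times would make the pair exceptional. So at most four passages contribute, and $B_{1}\lesssim D/r$. From (\ref{square}), (\ref{moments}) and H\"older's inequality,
\[
\tau^{-2}\Vert B_{1}\Vert^{2}\lesssim\tau^{-1}+(\tau^{2}r^{1/2})^{1/5}.
\]
This gives (\ref{enc1}) if $\tau\leq\tau_{1}:=\max(1,r^{-1/14})$. If $\tau>\tau_{1}$, cover $[0,\tau]$ by at most $2\tau/\tau_{1}$ intervals of length $\tau_{1}$ and use the triangle inequality.

Finally, $\avv{\cdot}$ is a contraction in $L^{2}$ and is unchanged by composition with $\Gamma_{t}$. The last claim follows from (\ref{enc1}) as $\tau\rightarrow\infty$.
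\end{proof}

\section{Random stellar dynamics}

In the slow time, $Z=(z_{1},...,z_{N})$ solves
\[
\frac{dx_{i}}{ds}=\frac{v_{i}}{M},\qquad\frac{dv_{i}}{ds}=\frac{K(x_{i})}{M}+F_{i},\qquad F_{i}=\frac{1}{N}\sum_{j\neq i}\mathcal{K}(x_{i},x_{j}).
\]
We work on an interval $[0,S]$ with $1\leq S\leq N$. Either $S=T$ is fixed (we may assume $T\geq1$), or $f$ and the observables do not depend on $s$. In both cases the bounds on them are uniform. Let $\mu_{s}=f_{s}^{\otimes N}$, which is invariant under $\Gamma_{t}$. In this section $\Vert\cdot\Vert_{q}$ is the $L^{q}$ norm for the appropriate tensor power of $f_{s}$. Functions of $Z$ under a time integral are evaluated along the solution.

\subsection{Definition up to a stopping time}

Let $\mathcal{O}$ be the open set of all $(s,Z)$ such that the $x_{i}$ are distinct and nonzero and all $f_{s}(z_{i})$ are positive. Let $s_{\ast}$ be the lifetime of the solution in $\mathcal{O}$. For $s<s_{\ast}$ define
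\[
\ell(s)=\sum_{i}\log f_{0}(z_{i}(0))-\sum_{i}\log f_{s}(z_{i}(s)).
\]
The flow is injective and preserves Lebesgue measure. Hence, for every $G\geq0$,
\begin{equation}
\E\left[\one_{s<s_{\ast}}e^{-\ell(s)}G(Z(s))\right]\leq\int G\,d\mu_{s}.\label{Liouville}
\end{equation}
Given $\lambda>0$, let $\sigma$ be the minimum of $S$, $s_{\ast}$ and the first time when $\ell=\lambda$. Then
\begin{equation}
\E\left[\one_{s<\sigma}G(Z(s))\right]\leq e^{\lambda}\int G\,d\mu_{s}.\label{dom}
\end{equation}
Limits as $N\rightarrow\infty$ are taken at fixed $\lambda$.

\begin{lemma}
\label{lemma exist}Almost surely $\sigma<s_{\ast}$.
\end{lemma}

\begin{proof}
For $s<\sigma$ the product of the $f_{s}(z_{i})$ is bounded below, hence so is each factor. Collisions are excluded by a logarithmic functional, as for point vortices in \cite{MP}. The functions $|v_{i}|/|x_{i}|$ and $|v_{i}-v_{j}|/|x_{i}-x_{j}|$ are $\mu_{s}$-integrable, by (\ref{basic}). By (\ref{dom}), $\log|x_{i}|$ and $\log|x_{i}-x_{j}|$ have a.s. finite variation on $[0,\sigma)$. So the trajectory stays in a compact subset of $\mathcal{O}$ and can be continued past $\sigma$.
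\end{proof}

\subsection{Removing the fast motion}

Fix $w\in C_{c}^{\infty}(0,1)$ with $w\geq0$ and $\int w=1$, and let $\overline{w}(t)=\int_{t}^{1}w$. For $\tau\geq1$ and a function $V_{s}(Z)$ set
\[
\A V=\frac{1}{\tau}\int_{0}^{\tau}w(t/\tau)\,V\circ\Gamma_{t}\,dt,\qquad
\Cor=\int_{0}^{\tau}\overline{w}(t/\tau)\,V\circ\Gamma_{t}\,dt,\qquad
\D=\partial_{s}+\sum_{i}F_{i}\cdot\nabla_{v_{i}}.
\]

\begin{lemma}
\label{lemma corr}Assume that $M\tau\leq1$, $V$ is continuous and $\Cor$ is of class $C^{1}$ on $\mathcal{O}$. Then
\[
\E\left[1\wedge\sup_{s\leq\sigma}\left|\int_{0}^{s}(V-\A V)\right|^{2}\right]\lesssim
e^{\lambda}SM\sup_{s\leq S}\left(\tau\Vert V_{s}\Vert_{2}^{2}+\Vert\D\Cor_{s}\Vert_{1}\right).
\]
\end{lemma}

\begin{proof}
An integration by parts shows that the derivative of $\Cor$ along the Kepler flow is $\A V-V$. Hence, along the solution,
\[
\frac{d}{ds}(M\Cor)=\A V-V+M\D\Cor.
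\]
The integral of the last term is controlled by (\ref{dom}), so it remains to estimate $\sup|M\Cor|$. Let $\gamma(y)=y^{2}/(1+y^{2})$. It is comparable to $1\wedge y^{2}$, and $|\gamma'(y)|\leq\min(1,2|y|)$. Thus
\[
\sup_{s\leq\sigma}\gamma(M\Cor)\leq M^{2}\Cor_{0}(Z(0))^{2}+\int_{0}^{\sigma}\left(2M|\Cor|\,|\A V-V|+M|\D\Cor|\right).
\]
Take expectations and use (\ref{dom}), $\Vert\Cor\Vert_{2}\leq\tau\Vert V\Vert_{2}$ and $\Vert\A V\Vert_{2}\leq\Vert V\Vert_{2}$.
\end{proof}

To an observable $\phi$ we associate the kernel
\[
k(z,z')=\mathcal{K}(x,x')\cdot\nabla_{v}\phi_{s}(z).
\]
Since $\phi$ is constant along Kepler orbits,
\begin{equation}
\frac{d}{ds}\phi_{s}(z_{i})=\partial_{s}\phi_{s}(z_{i})+\frac{1}{N}\sum_{j\neq i}k(z_{i},z_{j}).\label{weak}
\end{equation}
Let $0\leq\chi\leq1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $b$ put
\[
k^{b}=k\,\chi(|x|/b)\,\chi(|x'|/b)\,\chi(|x-x'|/b).
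\]
In $L^{1}$ and $L^{2}$ norms, the factor $f^{-1/3}$ allowed in the derivatives of $\phi$ is absorbed by the density. By Lemma \ref{lemma var} and (\ref{basic}),
\begin{equation}
\Vert k-k^{b}\Vert_{1}\lesssim b+\eta b^{1/2}.\label{cut}
\end{equation}

\begin{proposition}
\label{prop crude}There is an absolute constant $A$ with the following property. If $\varepsilon\leq N^{-A}$ and $\phi$ is an observable, then with probability tending to one
\[
\max_{i}\sup_{s\leq\sigma}\left|\int_{0}^{s}\frac{1}{N}\sum_{j\neq i}(k-\avv{k})(z_{i},z_{j})\right|\leq N^{-6}.
\]
\end{proposition}

\begin{proof}
Write
\[
k-\avv{k}=(k-k^{b})+\avv{k^{b}-k}+(\A k^{b}-\avv{k^{b}})+(k^{b}-\A k^{b}).
\]
The function $(t,t')\mapsto k^{b}(\Gamma_{t}z,\Gamma_{t'}z')$ is smooth and doubly periodic. Its derivatives up to order three are $O(f(z)^{-1/3}b^{-m})$, with $m$ absolute. So its Fourier coefficient of index $(l,l')\neq0$ is $O(f(z)^{-1/3}b^{-m}(|l|+|l'|)^{-3})$. The operator $\A$ multiplies this coefficient by $\widehat{w}(\tau(l/P+l'/P'))$, where $\widehat{w}(y)=\int w(t)e^{2\pi ity}dt$. The image of $\nu$ under $1/P$ has a bounded, compactly supported density. Hence the multiplier has $L^{1}(\nu\otimes\nu)$ norm $O(1/\tau)$, and
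\[
\Vert\A k^{b}-\avv{k^{b}}\Vert_{1}\lesssim b^{-m}/\tau.
\]
Choose $b=N^{-20}$ and $\tau=N^{10}b^{-m}$. The first three terms then have $L^{1}$ norm $O(N^{-10})$. By (\ref{dom}), their contribution, summed over $i$, has expectation $O(e^{\lambda}N^{-8})$.

For the last term apply Lemma \ref{lemma corr} to $V=N^{-1}\sum_{j\neq i}k^{b}(z_{i},z_{j})$. We have $\Vert V\Vert_{2}^{2}\lesssim b^{-5}$. By Lemma \ref{lemma var}, the derivatives of $k^{b}\circ\Gamma_{t}$ in $v$ and $v'$ are bounded by $Cf(z)^{-1/3}\tau b^{-4}$ times $p$ and $p'$ respectively. Since $p|\mathcal{K}|$ is $\nu\otimes\nu$-integrable, $\Vert\D\Cor\Vert_{1}\lesssim\tau^{2}b^{-4}$. The probability that this term contributes more than $N^{-6}/2$ for some $i$ is therefore $O(e^{\lambda}N^{14}M\tau^{2}b^{-5})$. It tends to zero if $A$ is large.
\end{proof}

\subsection{Integrability properties of the averaged interaction}

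For a kernel $g(z,z')$ write
\[
g_{1}(z)=\int g(z,z')f_{s}(z')dz',\qquad g_{2}(z')=\int g(z,z')f_{s}(z)dz,\qquad g_{0}=\int g_{1}f_{s},
\]
and define the doubly centered sum
\[
U[g]=\frac{1}{N}\sum_{i\neq j}\left(g(z_{i},z_{j})-g_{1}(z_{i})-g_{2}(z_{j})+g_{0}\right).
\]
Terms with different sets $\{i,j\}$ are orthogonal, so $\Vert U[g]\Vert_{2}\lesssim\Vert g\Vert_{2}$. Consequently
\begin{equation}
\operatorname{Var}_{\mu_{s}}\Big(\frac{1}{N}\sum_{i\neq j}g(z_{i},z_{j})\Big)\lesssim\Vert g\Vert_{2}^{2}+N\Vert g_{1}\Vert_{2}^{2}+N\Vert g_{2}\Vert_{2}^{2}.\label{variance}
\end{equation}

\begin{proposition}
\label{prop main}Assume (a) or (b), let $S=T$ and let $\phi$ be an observable. There are kernels $\widetilde{k}$, depending on $s$ and $N$ but not on $\lambda$, such that
\begin{equation}
\sup_{s\leq T}\Vert\widetilde{k}\Vert_{2}\lesssim1,\qquad\sup_{s\leq T}\Vert\widetilde{k}\one_{|\widetilde{k}|>N^{1/4}}\Vert_{2}\rightarrow0\label{UI}
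\end{equation}
and, for $s\leq\sigma$,
\begin{align*}
&\sum_{i}\phi_{s}(z_{i}(s))-\sum_{i}\phi_{0}(z_{i}(0))\\
&\qquad=\int_{0}^{s}\Big[\sum_{i}\Big(\partial_{s}\phi+\frac{N-1}{N}\av{k_{1}+k_{2}}\Big)(z_{i})-(N-1)k_{0}+U[\widetilde{k}]\Big]+\mathcal{R}_{N}(s),
\end{align*}
where $\sup_{s\leq\sigma}|\mathcal{R}_{N}(s)|\rightarrow0$ in probability.
\end{proposition}

\begin{proof}
In case (b) take $\widetilde{k}=\avv{k}$. The identity follows from (\ref{weak}) and Proposition \ref{prop crude}. In case (a) take
\[
b=N^{-1-\kappa/4},\qquad\tau=N^{\kappa/4},\qquad\widetilde{k}=\A k^{b}.
\]
Steps 1--3 prove the identity in case (a). Step 4 proves (\ref{UI}) in both cases.

\textbf{Step 1}. Sum (\ref{weak}) over $i$. By (\ref{cut}), (\ref{dom}) and $Nb\rightarrow0$, we may replace $k$ by $k^{b}$. Let $V$ be $N^{-1}\sum_{i\neq j}k^{b}(z_{i},z_{j})$ minus its $\mu_{s}$-mean. By (\ref{basic}),
\[
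\Vert k^{b}\Vert_{2}^{2}\lesssim\iint_{|x-x'|\geq b}\frac{p^{3}p'}{|x-x'|^{4}}dxdx'\lesssim\frac{1}{b},\qquad
|k_{1}^{b}|\lesssim f^{-1/3}p,\qquad|k_{2}^{b}|\lesssim1+\big|\log|x'|\big|.
\]
Hence (\ref{variance}) gives $\Vert V\Vert_{2}^{2}\lesssim1/b$.

\textbf{Step 2}. We estimate $\D\Cor$. Set
\[
G_{b}=\left(\frac{p^{2}+p'^{2}}{|x-x'|^{3}}+\frac{p^{4}+p'^{4}}{|x-x'|^{2}}\right)\one_{\min(|x|,|x'|,|x-x'|)\geq b}.
\]
By Lemma \ref{lemma var}, the derivatives of $k^{b}\circ\Gamma_{t}$ in $s$, $v$ and $v'$ are bounded by $Cf(z)^{-1/3}\tau(p+p')\,G_{b}\circ\Gamma_{t}$. The $s$-derivative of the mean subtracted in $V$ is $O(N)$. In the term of $\D\Cor$ which belongs to a pair $(i,j)$, the force of any third star is integrated out by (\ref{basic}). What remains of $F_{i}$ and $F_{j}$ is the mutual force. Thus
\begin{equation}
\Vert\D\Cor\Vert_{1}\lesssim N\tau+\tau\int_{0}^{\tau}\iint(p+p')\left(N+\frac{1}{|x-x'|^{2}}\right)G_{b}\circ\Gamma_{t}\,d\nu d\nu\,dt.\label{DC}
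\end{equation}
By invariance of $\nu$, (\ref{p average}) and (\ref{basic}), the part with the factor $N$ is at most $CN\tau^{2}\iint G_{b}\,d\nu d\nu\lesssim N\tau^{2}\log(1/b)$.

In the other part, the region $|x-x'|\leq b^{4}$ contributes $O(\tau^{2})$, because $G_{b}\lesssim b^{-4}$. For the rest put
\[
G=(p^{2}+p'^{2})|x-x'|^{-2}\one_{|x-x'|\geq b^{4}}.
\]
There we have $(p+p')|x-x'|^{-2}\lesssim G$, and everywhere $G_{b}\lesssim G/b$. Moreover $G\lesssim\sum_{r}(p^{2}+p'^{2})I_{r}$, with $O(\log(1/b))$ dyadic values of $r$. By invariance, positivity, and (\ref{enc2}) with its symmetric version,
\[
\int_{0}^{\tau}\iint G\,(G\circ\Gamma_{t})\,d\nu d\nu\,dt\leq\frac{1}{\tau}\left\Vert\int_{0}^{2\tau}G\circ\Gamma_{t}\,dt\right\Vert_{L^{2}(\nu\otimes\nu)}^{2}\lesssim\tau\log^{3}(1/b).
\]
Since $N\leq1/b$, (\ref{DC}) gives $\Vert\D\Cor\Vert_{1}\lesssim\tau^{2}b^{-1}\log^{3}(1/b)$. Now $M\tau^{2}/b\leq N^{-\kappa/4}$. By Lemma \ref{lemma corr} we may replace $k^{b}$ by $\widetilde{k}$.

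\textbf{Step 3}. By invariance of $f_{s}$ we have $\widetilde{k}_{j}=\A k_{j}^{b}$ for $j=1,2$, and $\widetilde{k}_{0}=k_{0}^{b}$. By Poisson summation, the $P$-periodization of $w(\cdot/\tau)/\tau$ is $1/P+O(\tau^{-m})$ for every $m$. So $\Vert\A g-\av{g}\Vert_{1}\lesssim\tau^{-m}\Vert g\Vert_{1}$ for functions of one particle. With (\ref{cut}) and $m>4/\kappa$,
\[
\Vert\widetilde{k}_{1}-\av{k_{1}}\Vert_{1}+\Vert\widetilde{k}_{2}-\av{k_{2}}\Vert_{1}+|\widetilde{k}_{0}-k_{0}|\lesssim b+\tau^{-m}=o(1/N).
\]
The identity follows from the definition of $U[\widetilde{k}]$ and (\ref{dom}).

\textbf{Step 4}. We have $|\widetilde{k}|\lesssim f(z)^{-1/3}\Xi$, where, summing over dyadic $r\leq8a_{+}$,
\[
\Xi=\sum_{r\geq b}\A(pI_{r})\quad\text{in case (a)},\qquad\Xi=\sum_{r}\avv{pI_{r}}\quad\text{in case (b)}.
\]
In case (b) we have used $\av{K}=0$ to remove the term with $\eta$. For any $r_{0}$, the part of $\Xi$ with $r\geq r_{0}$ is bounded by $Cr_{0}^{-2}$, by (\ref{p average}). By Lemma \ref{lemma enc}, the other part has $L^{2}(\nu\otimes\nu)$ norm $O(r_{0}^{1/28})$, plus $O(\tau^{-1/2}\log N)$ in case (a). Hence $\Xi$ is bounded in $L^{2}$ and $\iint\Xi^{2}\one_{\Xi>N^{1/8}}\,d\nu d\nu\rightarrow0$. Finally $\widetilde{k}^{2}f(z)f(z')\lesssim f(z)^{1/3}\Xi^{2}$. Where $|\widetilde{k}|>N^{1/4}$, either $\Xi>N^{1/8}$ or $f(z)^{1/3}\lesssim N^{-1/8}$. This proves (\ref{UI}).
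\end{proof}

\section{Main results}

In both statements the initial data are independent with an admissible density $f_{0}$.

\begin{theorem}
\label{Thm dom}Assume (a) or (b). For every $T>0$ there is a constant $C_{T}$ such that, for every $\lambda>0$, there are events $\Good_{N}$, invariant under permutations of the stars, with the following properties.

i) $\limsup_{N}\PP(\Good_{N}^{c})\leq C_{T}/\lambda$.

ii) On $\Good_{N}$ the solution exists without collisions for $s\in[0,T]$. For all such $s$ and all Borel sets $B$,
\[
\PP\left(\Good_{N}\cap\{Z(s)\in B\}\right)\leq e^{\lambda}\int_{B}f_{s}^{\otimes N}.
\]
\end{theorem}

If $f_{0}$ depends only on the energy, it is a steady solution of (\ref{ring}) with a radial potential. The next theorem identifies the time at which a star in such a cluster stops conserving its angular momentum. The slow time $s=\theta\sqrt{N}$ corresponds to $t=\theta/(\varepsilon\sqrt{N})$.

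\begin{theorem}
\label{Thm RR}Assume (b) and let $f_{0}$ be a function of $h$. There are constants $c,C,\theta_{0}>0$ and events $\Good_{N}$ with $\PP(\Good_{N})\rightarrow1$ such that:

i) on $\Good_{N}$ the solution exists without collisions for $s\leq\sqrt{N}$, and during this time the energy $h$ of every star changes by at most $N^{-6}$;

ii) for every $\theta\in(0,\theta_{0}]$ and all large $N$,
\[
c\,\theta\leq\E\left[\one_{\Good_{N}}\big|J(z_{1}(\theta\sqrt{N}))-J(z_{1}(0))\big|^{2}\right]^{1/2}\leq C\theta.
\]
\end{theorem}

\subsection{Remarks on the statements}

Theorem \ref{Thm dom} gives a bound by $f_{s}^{\otimes N}$, not convergence to it. Collective effects may change the Gaussian fluctuations, as in part (iii) of Theorem \ref{Thm intro}. Almost sure global existence for the $N$-body problem is an open question, and we do not use it: existence on $\Good_{N}$ is part of the conclusion. Theorem \ref{Thm RR} describes the coherent phase of resonant relaxation, in which the angular momentum drifts linearly in time. It says nothing on the random walk predicted in \cite{RT} for large $\theta$.

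\subsection{Proof of Theorem \ref{Thm dom}}

Apply Proposition \ref{prop main} to $\phi=\log f$. Then $k_{2}=\int\mathcal{K}\cdot\nabla_{v}f\,dz=0$, hence $k_{0}=0$. By (\ref{bracket}) and (\ref{ring}), $\av{k_{1}}=-\partial_{s}\phi$. So the one-body terms reduce to $N^{-1}\sum_{i}\partial_{s}\phi(z_{i})$. This has $L^{2}(\mu_{s})$ norm $O(N^{-1/2})$, because $\int f\,\partial_{s}\phi=0$. By (\ref{dom}),
\begin{equation}
\sup_{s\leq\sigma}\left|\ell(s)+\int_{0}^{s}U[\widetilde{k}]\right|\rightarrow0\quad\text{in probability.}\label{ell}
\end{equation}

We use the Bernstein inequality of Arcones and Gin\'e (\cite{AG}, Proposition 2.3). For kernels of order two, after symmetrization, it gives absolute constants $c_{1},c_{2}>0$ such that, for every bounded kernel $g$ and every $y>0$,
\[
\mu_{s}\left(|U[g]|\geq y\right)\leq c_{1}\exp\left(-\frac{c_{2}\,y}{\Vert g\Vert_{2}+\left(\Vert g\Vert_{\infty}\sqrt{y/N}\right)^{2/3}}\right).
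\]
Take $g=\widetilde{k}\one_{|\widetilde{k}|\leq N^{1/4}}$. By (\ref{UI}), the denominator is bounded for $y\leq\sqrt{N}$. Set $U'=U[g]\one_{|U[g]|\leq\sqrt{N}}$. There are constants $c,C>0$, independent of $\lambda$, $N$ and $s\leq T$, such that
\begin{equation}
\int e^{c|U'|}d\mu_{s}\leq C.\label{exp}
\end{equation}
Since $|U[g]|\leq4N^{5/4}$, we also have, by (\ref{UI}),
\[
\Vert U[\widetilde{k}]-U'\Vert_{1}\lesssim\Vert\widetilde{k}-g\Vert_{2}+N^{5/4}e^{-c\sqrt{N}}\rightarrow0
\]
uniformly in $s$. So (\ref{ell}) remains true with $U'$ in place of $U[\widetilde{k}]$.

Let $m(s)=\E\sup_{s'\leq s\wedge\sigma}\ell(s')$. The supremum lies in $[0,\lambda]$, hence (\ref{ell}) yields
\[
m(s)\leq\int_{0}^{s}\E\left[\one_{s'<\sigma}|U'|\right]ds'+o(1).
\]
Apply the inequality $y\leq\ell+e^{y-\ell}$ with $y=c|U'|$. By (\ref{Liouville}) and (\ref{exp}),
\[
c\,\E\left[\one_{s<\sigma}|U'|\right]\leq\E\left[\one_{s<\sigma}\ell(s)\right]+\int e^{c|U'|}d\mu_{s}\leq m(s)+C.
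\]
No factor $e^{\lambda}$ appears here. Gronwall's lemma gives $\limsup_{N}m(T)\leq C_{T}$, with $C_{T}$ independent of $\lambda$.

Let $\Good_{N}=\{\sup_{s\leq\sigma}\ell(s)<\lambda,\ \sigma<s_{\ast}\}$. Markov's inequality and Lemma \ref{lemma exist} give (i). On $\Good_{N}$ we have $\sigma=T<s_{\ast}$, and (ii) follows from (\ref{Liouville}).

\section{Proof of Theorem \ref{Thm RR}}

Write $f=f_{0}$ and $\mu=f^{\otimes N}$, and take $S=\sqrt{N}$, $\lambda=1$. Denote components of vectors by superscripts. We apply Proposition \ref{prop crude} to the observables
\[
h,\qquad J^{(1)},\ J^{(2)},\ J^{(3)},\qquad\varphi=J^{(1)}J^{(3)},\qquad q=(J^{(3)})^{2}-(J^{(1)})^{2}.
\]
Write $\overline{k}_{\phi}$ for the kernel $\avv{k}$ associated to $\phi$. It belongs to $L^{2}(f\otimes f)$, by (\ref{UI}).

\textbf{Step 1}. Let $\Good_{N}$ be the event where $\sigma<s_{\ast}$, the conclusion of Proposition \ref{prop crude} holds for these observables, and $f(z_{i}(0))\geq N^{-2}$ for all $i$. Since $\nu(\Omega)<\infty$, we have $\PP(\Good_{N})\rightarrow1$.

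For $\phi=h$ we have $k=\mathcal{K}(x,x')\cdot v$. A gradient field does no work along a closed orbit, so $\overline{k}_{h}=0$. Hence on $\Good_{N}$, up to time $\sigma$, each energy changes by at most $N^{-6}$. As $f$ is a Lipschitz function of $h$, this gives $|\ell|\lesssim N^{-3}$. Therefore $\sigma=S$ for large $N$, and (i) holds.

Put $Z_{\theta}=Z(\theta\sqrt{N})$ for $\theta\leq1$. By (\ref{Liouville}), the law of $Z_{\theta}$ on $\Good_{N}$ has a density $d_{\theta}\leq1+o(1)$ with respect to $\mu$. Its mass is $1-o(1)$, so
\begin{equation}
\sup_{\theta\leq1}\Vert d_{\theta}-1\Vert_{L^{4}(\mu)}\rightarrow0.\label{stationary}
\end{equation}

\textbf{Step 2}. We now bound increments by combining this approximate stationarity with second moments of pair sums, as Flandoli \cite{Fla} does for random point vortices. Below, $\Vert\cdot\Vert_{m}$ is the $L^{m}(\PP)$ norm on $\Good_{N}$ and $\Delta_{\theta}G=G(Z_{\theta})-G(Z_{0})$.

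If $\phi$ depends only on $J$, then $k=(x\wedge\mathcal{K})\cdot\nabla\phi(J)$. The mean field is radial, so $k_{1}=0$. Hence
\[
\mathcal{T}_{\phi}=N^{-1/2}\sum_{j\geq2}\overline{k}_{\phi}(z_{1},z_{j})
\]
is, conditionally on $z_{1}$, a normalized sum of independent centered terms. It is bounded in $L^{2}(\mu)$. On $\Good_{N}$, for the functions of $J$ in our list,
\begin{equation}
\Delta_{\theta}\phi(z_{1})=\int_{0}^{\theta}\mathcal{T}_{\phi}(Z_{\theta'})d\theta'+O(N^{-6}).\label{torque}
\end{equation}
Thus $\Vert\Delta_{\theta}\phi(z_{1})\Vert_{2}\lesssim\theta+o(1)$, which proves the upper bound in (ii).

Let $Y=N^{-1/2}\sum_{i}\varphi(z_{i})$. Since $\int\varphi f=0$, it is bounded in $L^{4}(\mu)$. The function $\nabla\varphi(J)$ is odd in $v$ and $f$ is even, so for $\varphi$ we also have $k_{2}=0$. Summing the analogue of (\ref{torque}) over all stars,
\[
\Delta_{\theta}Y=\int_{0}^{\theta}U[\overline{k}_{\varphi}](Z_{\theta'})d\theta'+O(N^{-5}),\qquad\text{hence}\qquad\Vert\Delta_{\theta}Y\Vert_{2}\lesssim\theta+o(1).
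\]
Set $Q=q(z_{1})Y$. As $q$ is bounded,
\begin{equation}
\Vert\Delta_{\theta}Q\Vert_{2}\lesssim\Vert\Delta_{\theta}Y\Vert_{2}+\Vert\Delta_{\theta}q(z_{1})\Vert_{4}\lesssim\theta^{1/2}+o(1).\label{slow}
\end{equation}

\textbf{Step 3}. For the lower bound we correlate the torque $\mathcal{T}=\mathcal{T}_{J^{(2)}}$ with the slow variable $Q$, in the manner of Mazur's inequality \cite{Maz}. By independence and centering, $\int Q\mathcal{T}d\mu=(1-1/N)c_{\ast}$, where
\[
c_{\ast}=\iint q(z)\,\big(x\wedge K(x-x')\big)^{(2)}\varphi(z')\,f(z)f(z')\,dzdz'.
\]
We have removed the orbit averages because $q$, $\varphi$, $f$ are $\Gamma$-invariant, and the term with $\eta$ because $\av{K}=0$.

Let $\Pi(|x|)=\frac{1}{3}\int|v|^{2}f\,dv$. By isotropy, $\int J^{(i)}J^{(j)}f\,dv=\Pi\,(|x|^{2}\delta_{ij}-x^{(i)}x^{(j)})$. So
\[
\int\varphi f\,dv=-\Pi\,x^{(1)}x^{(3)},\qquad\int qf\,dv=\Pi\,\big((x^{(1)})^{2}-(x^{(3)})^{2}\big).
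\]
The multipole expansion of $|x-x'|^{-1}$ has positive radial coefficients. Therefore $|\cdot|^{-1}\ast(\Pi x^{(1)}x^{(3)})=\Lambda(|x|)x^{(1)}x^{(3)}$ with $\Lambda>0$. The force generated by $\varphi f$ is $-\nabla(\Lambda x^{(1)}x^{(3)})$, and the second component of its torque is $\Lambda\,((x^{(1)})^{2}-(x^{(3)})^{2})$. We obtain
\[
c_{\ast}=\int\Pi\,\Lambda\,\big((x^{(1)})^{2}-(x^{(3)})^{2}\big)^{2}dx>0.
\]

The product $Q\mathcal{T}$ is bounded in $L^{4/3}(\mu)$. By (\ref{torque}), (\ref{stationary}) and (\ref{slow}),
\begin{align*}
\E\left[\one_{\Good_{N}}Q(Z_{0})\,\Delta_{\theta}J^{(2)}(z_{1})\right]
&=\int_{0}^{\theta}\E\left[\one_{\Good_{N}}\big(Q(Z_{\theta'})-\Delta_{\theta'}Q\big)\mathcal{T}(Z_{\theta'})\right]d\theta'+o(1)\\
&\geq c_{\ast}\theta-C\theta^{3/2}-o(1).
\end{align*}
Since $Q$ is bounded in $L^{2}(\mu)$, the Cauchy--Schwarz inequality gives the lower bound in (ii), provided $\theta_{0}$ is small.

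\section{Proof of Theorem \ref{Thm intro}}

Where the solution does not exist, define $Z(s)$ arbitrarily. Part (i) follows from Theorem \ref{Thm dom}, because $\lambda$ is arbitrary.

For part (ii), take $\lambda$ and then $N$ so large that $\PP(\Good_{N})\geq1/2$. Conditionally on $\Good_{N}$, the law of $Z(s)$ is symmetric and has density at most $2e^{\lambda}$ with respect to $\mu_{s}$. Its relative entropy is thus at most $\lambda+1$. Relative entropy with respect to a product measure is superadditive, so that of the $n$-particle marginal is at most $(\lambda+1)/\lfloor N/n\rfloor$. By Pinsker's inequality, the distance in (ii) is at most
\[
\PP(\Good_{N}^{c})+\sqrt{(\lambda+1)n/N}.
\]
Let $N\rightarrow\infty$ and then $\lambda\rightarrow\infty$.

For part (iii), solve on $[0,T]$ the backward linear equation
\begin{equation}
\partial_{s}\phi_{s}+\{\phi_{s},\av{\Phi[f_{s}]}\}+\av{\Phi[\{f_{s},\phi_{s}\}]}=0,\qquad\phi_{T}=\phi.\label{dual}
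\end{equation}
The transport field is of class $C^{2}$. By Lemma \ref{lemma potential}, the last term is a bounded operator on $C^{2}$, continuous in $s$. Duhamel's formula gives a solution in $C([0,T];C^{2})\cap C^{1}([0,T];C^{1})$, which is an observable.

By (\ref{bracket}), the second term of (\ref{dual}) is $\av{k_{1}}$. Integration by parts in $x$ and $v$ gives
\[
\int K(x-x')\cdot\nabla_{v}\phi_{s}\,f_{s}\,dz=-\int\frac{\{f_{s},\phi_{s}\}}{|x-x'|}dz.
\]
Together with $\av{K}=0$, this shows that the third term is $\av{k_{2}}$. Thus $\partial_{s}\phi+\av{k_{1}+k_{2}}=0$. Moreover, by (\ref{ring}),
\[
\frac{d}{ds}\int\phi_{s}f_{s}=\int(\partial_{s}\phi+\av{k_{1}})f_{s}=-k_{0}.
\]
Proposition \ref{prop main} now gives, on $\Good_{N}$,
\[
\left[\sum_{i}\Big(\phi_{s}(z_{i}(s))-\int\phi_{s}f_{s}\Big)\right]_{s=0}^{s=T}
=\int_{0}^{T}\Big(\frac{1}{N}\sum_{i}\partial_{s}\phi(z_{i})+k_{0}+U[\widetilde{k}]\Big)+\mathcal{R}_{N}(T).
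\]
By (\ref{dom}) and (\ref{UI}), the right-hand side is bounded in probability on $\Good_{N}$. Divide by $\sqrt{N}$ and recall that $\lambda$ is arbitrary. The random variable in (iii) then differs from $N^{-1/2}\sum_{i}(\phi_{0}(z_{i}(0))-\int\phi_{0}f_{0})$ by a term which tends to zero in probability. The classical central limit theorem gives a Gaussian limit with variance $\operatorname{Var}_{f_{0}}(\phi_{0})$.

\section{An open problem\label{sect open}}

Does propagation of chaos towards (\ref{ring}) hold, for a fixed number of stars, under the sole condition $M\rightarrow0$?

The exponent in (a) comes from two requirements. Forces at distances below $b$ are estimated in absolute value, which needs $Nb\ll1$. Encounters at distance $b$ are predicted by unperturbed Kepler motion, which needs $M\ll b$. To go further one should presumably average along the characteristics of the mean field, and then of the fluctuating field. For $M\gg N^{-1/2}$ we also expect that $f_{s}$ must be corrected in Theorem \ref{Thm dom}, since its error of order $M$ then exceeds the statistical fluctuations. We have no result in this range.

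\end{document}
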